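\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\O{\mathbb O}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\b{\mathfrak b}\def\m{\mathfrak m}
\def\n{\mathfrak n}\def\p{\mathfrak p}\def\r{\mathfrak r}\def\t{\mathfrak t}
\def\u{\mathfrak u}
\def\U{\mathcal U}\def\W{\mathcal W}\def\B{\mathcal B}\def\D{\mathcal D}
\def\Cmp{\mathcal C}\def\Sl{\mathcal S}\def\T{\mathcal T}
\def\cell{\mathbf c}
\def\la{\lambda}\def\al{\alpha}\def\om{\omega}
\def\gr{\operatorname{gr}}\def\CC{\operatorname{CC}}\def\Wh{\operatorname{Wh}}
\def\VA{\mathcal{V\!A}}\def\ann{\operatorname{Ann}}
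\def\Obar{\overline{\mathbb O}}

\title[Standard weights]{\boldmath Standard weights for finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite dimensional irreducible modules of integral central character over an arbitrary finite $W$-algebra by explicit data that do not involve Kazhdan--Lusztig cells. For regular central character they correspond canonically to the components of the Springer fiber, taken modulo the kernel of Lusztig's quotient. For distinguished nilpotent elements they are labelled by highest weights which generalize semistandard tableaux. For all nilpotent elements we decide which irreducible highest weight modules are finite dimensional. This solves, for integral central characters, the two problems posed by Brundan, Goodwin and Kleshchev.
\end{abstract}

\maketitle

\section{Introduction}

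The finite $W$-algebra $U(\g,e)$ of Premet \cite{P} quantizes the Slodowy slice through a nilpotent element $e$ of a complex semisimple Lie algebra $\g$. Its finite dimensional irreducible modules govern the primitive ideals of $U(\g)$ attached to the orbit $\O=G\cdot e$, and their classification is the central question of the subject. For $e=0$ they are labelled by dominant weights, and in type A by Young tableaux \cite{BK}. One would like labels of the same kind in general.

Brundan, Goodwin and Kleshchev \cite{BGK} set up a highest weight theory in which the Cartan subalgebra is replaced by $U(\g_0,e)$, where $\g_0$ is a Levi subalgebra containing $e$ as a distinguished element. This left two problems:
\begin{itemize}
\item[(1)] to label the finite dimensional irreducible $U(\g_0,e)$-modules by an explicit set $\mathcal L$;
\item[(2)] to determine those $\Lambda\in\mathcal L$ for which the irreducible highest weight module $L(\Lambda,e)$ is finite dimensional.
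\end{itemize}
Much has been learned since. Losev \cite{L1} identified the orbits of the component group $A=A(e)$ on finite dimensional irreducibles with the primitive ideals whose associated variety is $\Obar$. In \cite{L2} he reduced (2) to the computation of such varieties. Dodd \cite{D} proved that a module is determined by its characteristic cycle on the Springer fiber $\B_e$. Losev and Ostrik \cite{LO} then showed that, for integral central characters, the orbit over the ideal attached to a left cell $\sigma$ is $\bar A/H_\sigma$, where $\bar A=A/N$ is Lusztig's quotient and $H_\sigma$ is Lusztig's subgroup. This determines the $A$-set of irreducibles up to isomorphism. However it presupposes the partition of the Weyl group into cells, and it does not name the modules within an orbit. Explicit labels are known for special classes of orbits; see for example \cite{BK,BG}.

In this article we solve both problems for integral central characters, uniformly in all types. Suppose first that $e$ is even, as every distinguished element is. Let $\g=\bigoplus\g(j)$ be the Dynkin grading and $H$ be the Levi subgroup with Lie algebra $\h=\g(0)$. For an integral weight $\la$ put
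$$
\u_\la:=\bigoplus_{\al>0,\ \langle\la,\al^\vee\rangle\le0}\g_\al .
$$
We call $\la$ {\em standard} if it is strictly dominant for $\h$ and $\u_\la\cap\g(2)$ meets the open orbit $H\cdot e$. Such a weight defines a non-empty smooth Hessenberg variety $X_\la$ in the flag variety of $H$. It also defines a finite dimensional $U(\g,e)$-module $\Delta(\la,e)$, the pull-back of an irreducible $\h$-module along the Miura map. Theorem~\ref{standard} says that the finite dimensional irreducibles of integral central character are labelled by
$$
\{(\la,\om)\:|\:\la\text{ standard},\ \om\in\pi_0(X_\la)/N\}.
$$
The modules with first label $\la$ form a multiplicity-free quotient of $\Delta(\la,e)$, and all other composition factors have smaller labels. This answers (1).

The answer to (2) is Theorem~\ref{criterion}. The module $L(\Lambda,e)$ with $\Lambda=(\la,\om)$ is finite dimensional if and only if $\O$ is special, $\u_\la\subseteq\Obar$, and a maximality condition holds. The last condition is vacuous when $N$ acts trivially on the components of $\B_e$. We deduce a list of highest weights in which each primitive ideal of $U(\g)$ appears exactly once.

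Behind both answers is Theorem~\ref{main}. For any special $e$, it gives a canonical $A$-equivariant bijection
$$
\left\{\begin{array}{c}\text{finite dimensional irreducibles}\\ \text{of trivial central character}\end{array}\right\}
\longleftrightarrow\{\text{components of }\B_e\}/N,
$$
which sends a module to the leading term of its characteristic cycle. Hoang \cite[Conjecture 1.2]{H} conjectured that these two $A$-sets are isomorphic, checked this in exceptional types, and asked for a direct relation between modules and components. Theorem~\ref{main} provides one.

The proof restricts the characteristic cycle of a simple Harish-Chandra bimodule to the Slodowy slice. There it becomes a non-negative sum of products of cycles of $U(\g,e)$-modules. The conormal variety of the support has multiplicity one, and this singles out one module for each suitable component of $\B_e$. The theorems of Losev and Losev--Ostrik then show by counting that nothing is missed. Triangularity of leading terms was conjectured for associated varieties by Tanisaki \cite{Ta}, and established in classical types by McGovern \cite{M} and Trapa \cite{Tr}. Those results concern $A$-orbits, and they are the closest precedent for our argument. The varieties $X_\la$ are those of De Concini, Lusztig and Procesi \cite{DLP}.

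We do not settle the non-integral case. There our results label the $A$-orbits of irreducibles, but not the modules in an orbit; see Remark~\ref{nonint}.

Section 2 collects the known results that we use. Section 3 contains the geometry and the factorization of characteristic cycles. The canonical bijection is constructed in Section 4, and is applied to highest weight theory in Section 5. Section 6 has examples.

The ground field is $\C$, and $G$ is the simply connected group with Lie algebra $\g$. We apply our results to Levi subalgebras without comment, since the center of a reductive Lie algebra only contributes a polynomial tensor factor.

\section{Finite $W$-algebras and primitive ideals}

In this section we fix notation and state the results quoted later.

\subsection{Notation}\label{snot}
Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, with $\operatorname{ad}h$-eigenspaces $\g(j)$. Let $Q$ be its centralizer in $G$, so $A=Q/Q^\circ=\pi_0(G^e)$. We identify $\g$ with $\g^*$, and write $\chi$ for the functional given by $e$. The Slodowy slice is $\Sl:=e+\g^f$. The action map $G\times\Sl\to\g$ is smooth, and $\Sl\cap\Obar=\{e\}$.

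We fix a Levi subalgebra $\g_0$ containing the triple, in one of two ways:
\begin{itemize}
\item[(a)] $\g_0$ is minimal, so that $e$ is distinguished in $\g_0$;
\item[(b)] $e$ is even and $\g_0=\g$.
\end{itemize}
In both cases $e$ is even in $\g_0$. Choose a parabolic subalgebra $\g_0\oplus\g_+$ with Levi factor $\g_0$, and set
$$
\h:=\g_0(0),\qquad \r:=\g_0(>0)\oplus\g_+,\qquad \p:=\h\oplus\r .
$$
Fix a Borel subalgebra $\b=\t\oplus\u\subseteq\p$ with $\t\subseteq\h$. The corresponding subgroups are $G_0,H,P$ and $B$. The group $A_0:=\pi_0(G_0^e)$ acts on any $A$-set via its natural map to $A$. We order the Weyl group $W$ by the Bruhat order, and let $W^P$ be the set of $x\in W$ that are longest in $W_Hx$.

Write $\U$ for $U(\g)$, $L(\la)$ for the irreducible $\U$-module of highest weight $\la-\rho$, and $J(\la)$ for its annihilator. For $x\in W$ put $L_x:=L(-x\rho)$ and $J_x:=J(-x\rho)$. Let
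$$
\cell:=\{x\in W\:|\:\VA(J_x)=\Obar\},
$$
where $\VA$ denotes associated variety.

For an integral weight $\la$, let $\la^-$ be its antidominant conjugate, and $x_\la$ be the shortest element of $W$ with $\la=x_\la\la^-$. Put $\u_x:=\u\cap x\u x^{-1}$. Then $\u_{x_\la}$ is the space $\u_\la$ of the introduction. Also $x_\la\in W^P$ if and only if $\la$ is strictly dominant for $\h$.

\subsection{Harish-Chandra bimodules}\label{sHC}
Let $\n:=\g(<0)$, $\m:=\g(\le-2)$ and $\m_\chi:=\{y-\chi(y)\:|\:y\in\m\}$. For a Harish-Chandra $\U$-bimodule $K$ put
$$
K_\dagger:=(K/\m_\chi K)^{\operatorname{ad}\n},\qquad \W:=\U_\dagger .
$$
Thus $\W$ is the right-handed form of $U(\g,e)$. We need the following facts from \cite[Theorem 4.1.4]{Gi} and \cite[\S\S3.4--3.5]{L1}.
\begin{itemize}
\item[($\dagger$1)] $K\mapsto K_\dagger$ is an exact monoidal functor to $Q$-equivariant $\W$-bimodules.
\item[($\dagger$2)] A $G$-stable good filtration of $K$ induces a good Kazhdan filtration of $K_\dagger$, with $\gr K_\dagger=(\gr K)|_\Sl$. This is natural for filtered maps, including maps $K\otimes_\U K'\to K''$.
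\end{itemize}
The references use the left-handed form. Both forms of $K_\dagger$ are computed by the BRST complex with coefficients in $K$; see \cite[\S2.3]{BGK} and \cite[\S3]{Ar}. Hence the isomorphism of \cite[Corollary 2.9]{BGK} identifies them naturally in $K$, and we do not distinguish between them.

\subsection{Finite dimensional modules}
Let $\B:=G/B$, let $\B_e$ be the Springer fiber, and let $\Cmp$ be the set of its irreducible components. They all have dimension $d:=\dim\B-\frac12\dim\O$ \cite{Sp}. Let $Y$ be the set of isomorphism classes of finite dimensional irreducible $\W$-modules with the central character of the trivial $\g$-module. We say that a $\W$-module $V$ {\em lies over} an ideal $J$ of $\U$ if $J_\dagger V=0$. If $\O$ is special, $N$ denotes the kernel of the map from $A$ to Lusztig's quotient $\bar A$.

\begin{Theorem}[\cite{L1,BV,LO}]\label{known}
\hfill
\begin{enumerate}
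\item Each finite dimensional irreducible $\W$-module lies over a unique primitive ideal $J$ with $\VA(J)=\Obar$. The irreducible modules over any such $J$ form a single $A$-orbit.
\item If $\O$ is not special, no such $J$ has integral central character.
\item If $\O$ is special, then $\Q[Y]\cong\Q[\Cmp/N]$ as $A$-modules.
\end{enumerate}
\end{Theorem}

We comment on the form of (3). By \cite[Theorem 1.1, \S1.4]{LO}, we have $Y\cong\bigsqcup_\sigma\bar A/H_\sigma$, and $\Q[Y]$ is the part of the Springer representation $\Q[\Cmp]$ that belongs to the family of $\cell$. The group $N$ is the kernel of the action of $A$ on this part. So (3) says that a Springer representation attached to $\O$ and an irreducible representation of $\bar A$ always belongs to the family; cf. \cite[\S13.1]{Lu1}. This is clear when every irreducible representation of $\bar A$ occurs in $\Q[Y]$. That happens if $|\bar A|\le2$. It also happens in classical types, where some left cell has $H_\sigma=\{1\}$ \cite{Lu2}. In the remaining cases $\bar A$ is $S_3$, $S_4$ or $S_5$, and the assertion is read off from the tables in \cite[\S\S13.2--13.3]{C}.

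For special $\O$ it follows that $N$ acts trivially on $Y$, and that
\begin{equation}\label{count}
|Y|=|\Cmp/N|,\qquad |Y/A_0|=|\Cmp/NA_0|.
\end{equation}

\subsection{Translation}\label{strans}
Fix an antidominant integral weight $\la^-$. Let $T=\T\otimes_\U-$ be the translation functor from the trivial central character to that of $\la^-$. It sends $L_x$ to $L(\la)$ if $x=x_\la$ for some $\la\in W\la^-$, and to zero otherwise. The map $J_{x_\la}\mapsto J(\la)$ is a bijection onto the primitive ideals with this central character, and it preserves associated varieties \cite{Ja}. We also write $T$ for the functor $\T_\dagger\otimes_\W-$.

\begin{Lemma}\label{trans}
Let $V\in Y$ lie over $J_x$, where $x\in\cell$. If $TL_x=0$ then $TV=0$. Otherwise $TV$ is irreducible and lies over $\ann TL_x$. The functor $T$ is exact, and every finite dimensional irreducible $\W$-module with the central character of $\la^-$ is $TV$ for a unique $V\in Y$.
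\end{Lemma}

\begin{proof}
Let $\U_\rho$ and $\U_\la$ be the two central quotients of $\U$. By localization \cite{BB}, $\T$ is part of a Morita context $(\T,\T')$ of Harish-Chandra bimodules in which $\T\otimes\T'\to\U_\la$ is an isomorphism. Applying $\dagger$ gives a context with the same property. So on both sides $T$ is, up to Morita equivalence, truncation by an idempotent. Hence it is exact, and it maps the irreducibles that it does not kill bijectively onto the irreducibles of the target. As $\T_\dagger$ and $\T'_\dagger$ are finitely generated on each side, finite dimensional modules correspond.

Let $I$ be the image of $\T'\otimes\T\to\U_\rho$, and view $J_x$ in $\U_\rho$. Then $TL_x=0$ if and only if $I\subseteq J_x$, and $TV=0$ if and only if $I_\dagger V=0$. These conditions agree. Indeed, if $I\not\subseteq J_x$ then $e\notin\VA(I+J_x)$, so $I_\dagger+(J_x)_\dagger$ is the unit ideal. Finally $J':=\ann TL_x$ satisfies $\T'J'\T\subseteq J_x$, whence $J'_\dagger TV=0$.
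\end{proof}

\subsection{Highest weight modules}\label{shw}
Assume that we are in case (a). Let $\{V_\Lambda\:|\:\Lambda\in\mathcal L\}$ be the finite dimensional irreducible $U(\g_0,e)$-modules. Every finite dimensional irreducible $\W$-module is $L(\Lambda,e)$ for a unique $\Lambda\in\mathcal L$ \cite[Corollary 4.6]{BGK}. The construction of $L(\Lambda,e)$ is equivariant for $Q\cap G_0$, hence for $A_0$. Let $J_0(\la)$ be the annihilator of the irreducible $\g_0$-module of highest weight $\la-\rho$, where $\rho$ still refers to $\g$.

\begin{Theorem}[{\cite[Corollary 4.8]{BGK}, \cite[Theorem 5.1.1]{L2}}]\label{hw}
Suppose that $V_\Lambda$ lies over $J_0(\la)$, with $\VA(J_0(\la))=\overline{G_0\cdot e}$. Then $L(\Lambda,e)$ has the central character of $L(\la)$. It is finite dimensional if and only if $\VA(J(\la))=\Obar$, and then it lies over $J(\la)$.
\end{Theorem}

\section{Characteristic cycles}

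We now relate components of $\B_e$ to elements of $W$, and cycles of $\W$-modules to cycles of Schubert varieties.

\subsection{Components of the Springer fiber}
For $x\in W^P$ put
$$
X_x:=\B_e\cap HxB/B=\{gxB\:|\:g\in H,\ g^{-1}\cdot e\in\u_x\cap\g_0(2)\}.
$$
Call $x$ {\em standard} if $X_x\neq\emptyset$, that is, if $\u_x\cap\g_0(2)$ meets the open orbit $H\cdot e$. An integral weight $\la$ is {\em standard} if $x_\la$ lies in $W^P$ and is standard, and then we put $X_\la:=X_{x_\la}$. This condition and this variety depend only on the numbers $\langle\la,\al^\vee\rangle$ for the roots $\al$ of $\g_0$.

For $C\in\Cmp$, let $x(C)\in W^P$ be the element $x$ such that $C\cap PxB/B$ is dense in $C$. Clearly $x(aC)=x(C)$ for $a\in A_0$. We will use the equality
\begin{equation}\label{half}
\dim P\cdot e=\tfrac12\dim\O .
\end{equation}
It holds because $[\p,e]=\g_0(>0)\oplus[\g_+,e]$, $e$ is even in $\g_0$, and $\g_+$ is dual to the opposite nilradical as an $\mathfrak{sl}_2$-module.

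\begin{Lemma}\label{comp}
An element $x\in W^P$ is of the form $x(C)$ if and only if it is standard and $\u_x\subseteq\Obar$. In that case the components $C$ with $x(C)=x$ form a single $A_0$-orbit, and $C\mapsto C\cap X_x$ is a bijection from this orbit to $\pi_0(X_x)$.
\end{Lemma}

\begin{proof}
Let $\Lambda_x$ be the conormal bundle of $PxB/B$. It is smooth and irreducible of dimension $\dim\B$. The moment map sends it onto $P\cdot\u_x\subseteq\r$, and its fiber over $e$ is $F_x:=\B_e\cap PxB/B$. So the preimage of $P\cdot e$ is $P\times_{P^e}F_x$.

Choose a central cocharacter $\theta$ of $G_0$ with positive weights on $\g_+$. For $k\gg0$, the cocharacter $k\theta+h$ scales $e$ and contracts $PxB/B$ onto $HxB/B$. It therefore contracts $F_x$ onto $X_x$, so that $\pi_0(F_x)=\pi_0(X_x)$.

Suppose $x=x(C)$. Then $\dim F_x=d$, so $x$ is standard. By \eqref{half}, $P\times_{P^e}F_x$ is dense in $\Lambda_x$. Hence $\u_x\subseteq\overline{P\cdot e}\subseteq\Obar$.

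Conversely, suppose that $x$ is standard and $\u_x\subseteq\Obar$. The irreducible set $P\cdot\u_x$ contains $P\cdot e$. It lies in $\u\cap\Obar$, which has dimension $\frac12\dim\O$ \cite{Sp}. So $P\times_{P^e}F_x$ is open in $\Lambda_x$. It follows that $F_x$ is smooth of pure dimension $d$, and that $\pi_0(P^e)=A_0$ permutes its components transitively. Their closures are exactly the $C\in\Cmp$ with $x(C)=x$.
\end{proof}

Say that a point of $\B\times\B$ has relative position $x$ if it is conjugate to $(xB,B)$. For $C,C'\in\Cmp$, let $w(C,C')$ be the relative position of a general point of $C\times C'$.

\begin{Lemma}\label{czero}
There is an $A_0$-stable component $C_0\in\Cmp$ such that $w(C,C_0)=x(C)$ for all $C\in\Cmp$.
\end{Lemma}

\begin{proof}
Let $C_0$ be the closure of $(G^e)^\circ P/B$. It lies in $\B_e$ because $P\cdot e\subseteq\u$. It has dimension $d$ by \eqref{half}, and it is stable under $G_0^e\subseteq P$. The map
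$$
C\times(G^e)^\circ\times P\to C\times C_0,\qquad (b,z,p)\mapsto(zb,zpB)
$$
is dominant. The pair $(zb,zpB)$ is conjugate to $(p^{-1}b,B)$. For general $b$ and $p$, the point $p^{-1}b$ lies in the open $B$-orbit of $Px(C)B/B$, which is $Bx(C)B/B$.
\end{proof}

\subsection{Cycles of modules}\label{scc}
We recall the characteristic cycle of a module in $Y$, in the language of directed algebras; see \cite{D}, \cite[\S6]{Gi} and \cite[\S2]{GS}. Let $\mathcal O(1)$ be the ample line bundle on $\B$ of weight $\rho$. Put
$$
R:=\bigoplus_{n\ge0}R_n,\qquad R_n:=H^0(T^*\B,\mathcal O(n)).
$$
Then $\operatorname{Proj}R|_\Sl$ is the preimage $\widetilde\Sl$ of $\Sl$ in $T^*\B$. For $m\ge n\ge0$, let $\D_{m,n}$ be the space of global differential operators from $\mathcal O(n)$ to $\mathcal O(m)$. It is a Harish-Chandra bimodule with $\gr\D_{m,n}=R_{m-n}$, and it gives a Morita equivalence between two regular central quotients of $\U$.

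Let $V$ be a finite dimensional $\W$-module of trivial central character, and put $V_n:=(\D_{n,0})_\dagger\otimes_\W V$. Consider filtrations of all the $V_n$ that are bounded below and compatible with the maps $(\D_{m,n})_\dagger\otimes V_n\to V_m$. Call such a system {\em good} if $\bigoplus_n\gr V_n$ is finitely generated over $R|_\Sl$. The tensor product filtrations coming from a filtration of $V$ form a good system.

A good system defines a coherent sheaf on $\widetilde\Sl$, supported on $\B_e$. Let $m(V,C)\in\Z_{\ge0}$ be its length at the generic point of $C\in\Cmp$, and set
$$
\CC(V):=\sum_{C\in\Cmp}m(V,C)[C].
$$
Two good systems differ by a bounded shift, uniformly in $n$. So the usual argument shows that $\CC(V)$ does not depend on the choice, and that it is additive on exact sequences. Since $Q$ acts on all the data, $\CC$ is $A$-equivariant. Taking Hilbert polynomials gives
\begin{equation}\label{growth}
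\dim V_n=\deg\CC(V)\,\frac{n^d}{d!}+O(n^{d-1}),
\end{equation}
where degrees are taken with respect to $\mathcal O(1)$.

Let $\D^t_{m,n}$ be the bimodule obtained from $\D_{m,n}$ by exchanging sides via the antipode. Using these bimodules, we get multiplicities $m'(V',C')$ for right modules $V'$. Using $\D_{m,n}\otimes\D^t_{m,n}$, we get an additive cycle on $\B_e\times\B_e$ for finite dimensional $\W$-bimodules. Product filtrations show that the multiplicity of $C\times C'$ in the cycle of $V\otimes V'$ is $m(V,C)\,m'(V',C')$.

\subsection{Cycles of bimodules}
Let $\mathcal M_x$ be the simple $G$-equivariant $D$-module on $\B\times\B$ attached to the orbit of relative position $x$. Its global sections form a simple Harish-Chandra bimodule $K_x$, with left annihilator $J_x$. Change the sign on the second cotangent bundle, so that the conormal variety $Z_y$ of the orbit of position $y$ becomes a component of the Steinberg variety $Z:=T^*\B\times_\g T^*\B$. The characteristic cycle of $\mathcal M_x$ is
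\begin{equation}\label{tri}
\sum_{y\le x}n_{y,x}[Z_y],\qquad n_{y,x}\in\Z_{\ge0},\quad n_{x,x}=1,
\end{equation}
and the image of its support in $\g$ is $\VA(J_x)$. The same integers $n_{y,x}$ give the characteristic cycle of the localization of $L_x$, which is supported on $\overline{BxB/B}$. For all this see \cite{BoB}. As the image of $Z_x$ contains $\u_x$, we have
\begin{equation}\label{incl}
\u_x\subseteq\VA(J_x).
\end{equation}

\begin{Proposition}\label{factor}
Let $x\in\cell$. Then for all $C,C'\in\Cmp$,
$$
n_{w(C,C'),x}=\sum_{V,V'}[(K_x)_\dagger:V\otimes V']\,m(V,C)\,m'(V',C'),
$$
where $V$ and $V'$ run over the finite dimensional irreducible left and right $\W$-modules of trivial central character.
\end{Proposition}

\begin{proof}
The bimodule $(K_x)_\dagger$ is finite dimensional by ($\dagger$2). The right hand side is the multiplicity of $C\times C'$ in its cycle. We compute this cycle from another good system.

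Choose a $G$-stable good filtration of $\mathcal M_x$, and put $\mathcal F:=\gr\mathcal M_x$. The diagonal vector fields preserve the filtration, so $\mathcal F$ is a $G$-equivariant sheaf on the scheme $Z$. Consider the filtered bimodules
$$
K^{(n)}:=\Gamma(\mathcal M_x\otimes\mathcal O(n,n))=\D_{n,0}\otimes_\U K_x\otimes_\U\D^t_{n,0}.
$$
We have $\gr K^{(n)}\subseteq\Gamma(\mathcal F(n,n))$, with equality for $n\gg0$ by Serre vanishing. By ($\dagger$1) and ($\dagger$2), the $K^{(n)}_\dagger$ form a good system for $(K_x)_\dagger$. Its sheaf is the restriction $\mathcal F|_\Sl$ of $\mathcal F$ to $Z\times_\g\Sl$.

The action map $G\times(Z\times_\g\Sl)\to Z$ is smooth, and it pulls $\mathcal F$ back to $\mathcal O_G\boxtimes\mathcal F|_\Sl$. The image of $G\times C\times C'$ lies in $Z_{w(C,C')}$ and has dimension $\dim\O+2d=2\dim\B$, so it is dense there. Smooth morphisms preserve multiplicities. Hence the multiplicity of $\mathcal F|_\Sl$ along $C\times C'$ is $n_{w(C,C'),x}$.
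\end{proof}

For $x\in\cell$ and $V\in Y$, put
$$
k_x(V):=\sum_{V'}[(K_x)_\dagger:V\otimes V']\,m'(V',C_0)\in\Z_{\ge0}.
$$

\begin{Corollary}\label{key}
Let $x\in\cell$. The function $k_x$ is $A_0$-invariant, and it vanishes on modules that do not lie over $J_x$. For all $C\in\Cmp$,
$$
n_{x(C),x}=\sum_{V\in Y}k_x(V)\,m(V,C).
$$
\end{Corollary}

\begin{proof}
The bimodule $(K_x)_\dagger$ is $Q$-equivariant and is killed on the left by $(J_x)_\dagger$. The component $C_0$ is $A_0$-stable. Now take $C'=C_0$ in Proposition~\ref{factor} and use Lemma~\ref{czero}.
\end{proof}

\section{The classification}

Throughout this section $\O$ is special. Recall that even orbits are special.

\subsection{Leading components}
Call a component $C\in\Cmp$ {\em leading} if $x(C)\in\cell$.

\begin{Lemma}\label{lead}
Let $C$ be a leading component and $x:=x(C)$.
\begin{enumerate}
\item There is a unique $V_C\in Y$ with $k_x(V_C)\,m(V_C,C)\neq0$. It lies over $J_x$, and $k_x(V_C)=m(V_C,C)=1$. Moreover $V_{aC}=aV_C$ for $a\in A_0$.
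\item If $m(V_C,D)\neq0$ then $x(D)\le x$, with equality only if $V_D=V_C$.
\item For $g\in N$ we have $x(gC)\le x$, with equality only if $V_{gC}=V_C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Corollary~\ref{key} and \eqref{tri}, the non-negative integers $k_x(V)\,m(V,C)$ sum to $1$. This gives (1), the last assertion following from uniqueness.

If $m(V_C,D)\neq0$, then Corollary~\ref{key} gives $n_{x(D),x}\neq0$, so $x(D)\le x$. If equality holds then $D$ is leading, and $V_C$ has the property that defines $V_D$. This proves (2).

As $N$ fixes $V_C$, we have $m(V_C,gC)=m(V_C,C)=1$ for $g\in N$. So (3) follows from (2).
\end{proof}

\begin{Lemma}\label{even}
In case {\rm(b)} every component is leading. Moreover $\la\mapsto J(\la)$ is a bijection from the standard weights to the primitive ideals with integral central character and associated variety $\Obar$.
\end{Lemma}

\begin{proof}
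Here $A_0=A$ and $G\cdot\r=\Obar$. For $x\in W^P$ the module $L_x$ lies in the parabolic category $\mathcal O$ for $\p$, so $\VA(J_x)\subseteq\Obar$. If $x$ is standard then $\u_x$ meets $\O$, so $x\in\cell$ by \eqref{incl}. By Lemma~\ref{comp}, every component is leading, and the standard elements of $W^P$ correspond bijectively to the $A$-orbits on $\Cmp$.

Suppose that $J_{x(C)}=J_{x(C')}$. By Theorem~\ref{known}(1), we have $V_{C'}=aV_C=V_{aC}$ for some $a\in A$. Lemma~\ref{lead}(2) gives $x(C')\le x(aC)=x(C)$, and equality holds by symmetry. So $x\mapsto J_x$ is injective on standard elements. There are $|\Cmp/A|$ of them, and $|\Cmp/A|=|Y/A|$ by \eqref{count}. By Theorem~\ref{known}(1), this proves the second assertion for the trivial central character. The general case follows by translation, as in \S\ref{strans}.
\end{proof}

\begin{Lemma}\label{enough}
In case {\rm(a)}, every $NA_0$-orbit on $\Cmp$ contains exactly one $A_0$-orbit of leading components. In particular every $N$-orbit contains a leading component.
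\end{Lemma}

\begin{proof}
Suppose that $C$ and $C'=gaC$ are leading, with $g\in N$ and $a\in A_0$. Lemma~\ref{lead}(3) gives $x(C')\le x(aC)=x(C)$, and equality holds by symmetry. So $C'\in A_0C$ by Lemma~\ref{comp}. Thus each $NA_0$-orbit contains at most one $A_0$-orbit of leading components.

By Lemma~\ref{comp} and \eqref{incl}, the number of $A_0$-orbits of leading components is the number of standard $x\in W^P\cap\cell$. We compute this number using highest weight theory. Apply Theorem~\ref{known}(1) and Lemma~\ref{even} to the even element $e$ of $\g_0$. Together with Theorem~\ref{hw}, they show that the $A_0$-orbits of those $\Lambda\in\mathcal L$ for which $L(\Lambda,e)$ has trivial central character correspond bijectively to the standard $x\in W^P$. The orbit attached to $x$ is the one over $J_0(-x\rho)$. By Theorem~\ref{hw}, the modules $L(\Lambda,e)$ in this orbit are finite dimensional if and only if $x\in\cell$.

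So the number in question is $|Y/A_0|$. By \eqref{count} this equals $|\Cmp/NA_0|$, and the first assertion follows. The second holds because $N$ is normal in $A$, and $A_0$ preserves the set of leading components.
\end{proof}

\subsection{The canonical bijection}
Let $\om\in\Cmp/N$, and write $[\om]$ for the sum of the components in $\om$. In both cases (a) and (b), $\om$ contains a leading component $C$. By Lemma~\ref{lead}(3), the element $x(\om):=x(C)$ is the greatest value of $x(\cdot)$ on $\om$, and the module $V_\om:=V_C$ does not depend on the choice of $C$.

\begin{Theorem}\label{main}
Let $\O$ be special. The map $\om\mapsto V_\om$ is an $A$-equivariant bijection $\Cmp/N\to Y$. The module $V_\om$ lies over $J_{x(\om)}$, and
$$
\CC(V_\om)\in[\om]+\sum_{x(\om')<x(\om)}\Z_{\ge0}\,[\om'].
$$
This is the only bijection $f:\Cmp/N\to Y$ such that $[\om]$ occurs in $\CC(f(\om))$ for all $\om$. In particular it does not depend on the choices made in \S\ref{snot}.
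\end{Theorem}

\begin{proof}
The map $C\mapsto V_C$ on leading components is $A_0$-equivariant. If $V_C=V_{C'}$ then $x(C)=x(C')$ by Lemma~\ref{lead}(2), so $C'\in A_0C$. Hence the induced map from $A_0$-orbits of leading components to $Y/A_0$ is injective. Both sets have $|\Cmp/NA_0|$ elements, by Lemmas~\ref{even} and \ref{enough} and \eqref{count}. So the induced map is bijective, and $\om\mapsto V_\om$ is surjective. As $|Y|=|\Cmp/N|$, it is a bijection.

The cycle $\CC(V_\om)$ is $N$-invariant, and it contains $[\om]$ exactly once by Lemma~\ref{lead}(1). Suppose that it contains $[\om']$. Apply Lemma~\ref{lead}(2) to a leading component $D\in\om'$. Either $x(\om')<x(\om)$, or $V_{\om'}=V_\om$ and so $\om'=\om$. This proves the formula.

Let $f$ be as in the statement, and write $f(\om)=V_{s(\om)}$ for a permutation $s$. For each $\om$, either $s(\om)=\om$ or $x(\om)<x(s(\om))$. This forces $s=1$. Finally, for $a\in A$ the bijection $\om\mapsto a^{-1}V_{a\om}$ has the property required of $f$, so $V_{a\om}=aV_\om$.
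\end{proof}

\begin{Corollary}
The characteristic cycle map is an isomorphism from $\Z[Y]$ onto $H_{2d}(\B_e,\Z)^N$. Moreover $\Cmp/N\cong\bigsqcup_\sigma\bar A/H_\sigma$ as $\bar A$-sets, where $\sigma$ runs over the left cells in $\cell$.
\end{Corollary}

\begin{proof}
Combine Theorem~\ref{main} with \cite[Theorem 1.1]{LO}.
\end{proof}

\subsection{Integral central characters}
For a simple root $\al$, an {\em $\al$-line} is a fiber of the map from $G/B$ to $G/P_\al$, where $P_\al\supset B$ is the corresponding minimal parabolic subgroup.

\begin{Theorem}\label{sing}
Let $\O$ be special and $\la^-$ be antidominant and integral. Let $\Cmp(\la^-)$ be the set of $C\in\Cmp$ that are not unions of $\al$-lines for any simple root $\al$ orthogonal to $\la^-$. Then $\om\mapsto TV_\om$ is a bijection from $\Cmp(\la^-)/N$ to the set of finite dimensional irreducible $\W$-modules with the central character of $\la^-$.
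\end{Theorem}

\begin{proof}
Let $C\in\om$ be leading and $x:=x(C)$. By Lemma~\ref{trans}, it is enough to show that $C$ is a union of $\al$-lines if and only if $xs_\al<x$. The latter condition says that the Schubert variety $\overline{PxB/B}=\overline{P\cdot C}$ is a union of $\al$-lines. This is certainly so if $C$ is.

Conversely, suppose $xs_\al<x$, and let $b\in C\cap PxB/B$. The covector $e$ is conormal to the Schubert variety at $b$, so it vanishes on the tangent to the $\al$-line through $b$. Hence this line lies in $\B_e$. The union of the $\al$-lines meeting $C$ is then an irreducible subset of $\B_e$ containing $C$, so it equals $C$.
\end{proof}

\section{Highest weight theory}

We can now solve the two problems from the introduction.

\subsection{Standard modules}\label{sstd}
In this subsection we are in case (b). Then $\m=\n=\g(<0)$, and $\W$ is a subalgebra of $U(\p)$ \cite[Theorem 2.4]{BGK}. The composite $\W\to U(\p)\to U(\h)$ is the Miura map. For an integral weight $\la$ that is strictly dominant for $\h$, let $E(\la)$ be the irreducible $\h$-module of highest weight $\la-\rho$. Define the {\em standard module}
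$$
\Delta(\la,e):=\text{the pull-back of }E(\la)\text{ to }\W .
$$

For a $\U$-module $M$, the space $\Wh(M):=M/\m_\chi M$ is a $\W$-module. The parabolic Verma module $M_P(\la):=\U\otimes_{U(\p)}E(\la)$ satisfies $\Wh(M_P(\la))=\Delta(\la,e)$. Skryabin's equivalence (see the appendix to \cite{P}), applied to the right module $K/\m_\chi K$, gives
\begin{equation}\label{skr}
\Wh(K\otimes_\U M)\cong K_\dagger\otimes_\W\Wh(M)
\end{equation}
for any Harish-Chandra bimodule $K$.

Let $\mathcal O^P$ be the integral part of the parabolic category $\mathcal O$. Each $M\in\mathcal O^P$ has a $P$-stable good filtration, and then $\gr M$ is a $P$-equivariant coherent sheaf on $\r$. The next lemma is well known; compare \cite{Ly} and \cite{L3}.

\begin{Lemma}\label{exact}
The functor $\Wh$ is exact on $\mathcal O^P$, and $\dim\Wh(M)$ is the generic rank of $\gr M$ on $\r$.
\end{Lemma}

\begin{proof}
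Put $\m':=\g(\le-4)$. Each $H_i(\m',M)$ is a finitely generated $H$-equivariant module over $U(\m/\m')=\C[\g(2)]$, so it is locally free over $H\cdot e$. The filtration of $M$ gives a spectral sequence converging to these modules. It starts from $\operatorname{Tor}_i^{\C[\r]}(\gr M,\C[\g(2)])$.

As $\gr M$ is locally free over the open orbit $P\cdot e$, these Tor modules are torsion for $i>0$. So $H_i(\m',M)$ vanishes over $H\cdot e$ for $i>0$, while $H_0(\m',M)$ has the same rank as $\gr M$. By the Hochschild--Serre spectral sequence, $H_i(\m,M\otimes\C_{-\chi})$ is zero for $i>0$, and for $i=0$ its dimension is that rank.
\end{proof}

\begin{Lemma}\label{mult}
Let $x\in W^P$. If $x\notin\cell$ then $\Wh(L_x)=0$. If $x\in\cell$ then $[\Wh(L_x):V]=k_x(V)$ for all $V\in Y$.
\end{Lemma}

\begin{proof}
If $x\notin\cell$ then $e\notin\VA(J_x)$, and Lemma~\ref{exact} applies. Suppose $x\in\cell$. The module $\Wh(L_x)$ is $Q$-equivariant and lies over $J_x$. So its composition factors are the modules in the $A$-orbit $\Omega$ over $J_x$, each with the same multiplicity $k$. By Corollary~\ref{key}, the function $k_x$ is supported on $\Omega$, where it takes a constant value $k'$. Put
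$$
\delta:=\sum_{V\in\Omega}\deg\CC(V),
$$
which is positive by Theorem~\ref{main}. We compute the leading term of the dimension of $\Wh(\D_{n,0}\otimes_\U L_x)$ in two ways.

By \eqref{skr} and \eqref{growth}, it is $k\delta\,n^d/d!$.

On the other hand, let $\mathcal G$ be the associated graded sheaf of the localization of $L_x$, for a $P$-stable good filtration. It is a $P$-equivariant sheaf on the scheme $T^*\B\times_\g\r$. For $n\gg0$ we have $\gr(\D_{n,0}\otimes_\U L_x)=\Gamma(\mathcal G(n))$. Over the open orbit $P\cdot e$, the sheaf $\mathcal G$ is induced from its restriction $\mathcal G_e$ to the fiber over $e$. So Lemma~\ref{exact} shows that our dimension is $\dim\Gamma(\mathcal G_e(n))$. The multiplicity of $\mathcal G_e$ along $C$ is that of $\mathcal G$ along the conormal bundle $\Lambda_{x(C)}$, namely $n_{x(C),x}$. By Corollary~\ref{key}, the leading term is therefore $k'\delta\,n^d/d!$. Hence $k=k'$.
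\end{proof}

Let $\la$ be a standard weight. By Lemma~\ref{comp}, we can regard $\pi_0(X_\la)/N$ as the set of $\om\in\Cmp/N$ with $x(\om)=x_\la$. For such $\om$ put $V_{\la,\om}:=TV_\om$, where $T$ is translation to the central character of $\la$.

\begin{Theorem}\label{standard}
Let $e$ be even, for example distinguished.
\begin{enumerate}
\item The modules $V_{\la,\om}$, for $\la$ standard and $\om\in\pi_0(X_\la)/N$, are a complete set of pairwise non-isomorphic finite dimensional irreducible $\W$-modules of integral central character. The module $V_{\la,\om}$ lies over $J(\la)$, and $aV_{\la,\om}=V_{\la,a\om}$ for $a\in A$.
\item For $\la$ standard there is a surjection
$$
\Delta(\la,e)\twoheadrightarrow\Wh(L(\la))\cong\bigoplus_{\om\in\pi_0(X_\la)/N}V_{\la,\om}.
$$
Every composition factor $V_{\mu,\om'}$ of its kernel has $\mu<\la$.
\item If $\la$ is strictly dominant for $\h$ but not standard, then every composition factor $V_{\mu,\om'}$ of $\Delta(\la,e)$ has $\mu<\la$.
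\end{enumerate}
\end{Theorem}

\begin{proof}
Part (1) follows from Theorem~\ref{main} and Lemma~\ref{trans}.

Let $x\in W^P$ be standard. By Lemmas~\ref{mult} and \ref{lead}(1), the composition factors of $\Wh(L_x)$ are the $V_\om$ with $x(\om)=x$, each occurring once. They form one $A$-orbit and the socle is $Q$-stable, so $\Wh(L_x)$ is semisimple. By \eqref{skr}, $\Wh$ commutes with $T$. This gives the isomorphism in (2).

Now let $\nu$ be any integral weight that is strictly dominant for $\h$. Suppose that $V_{\mu,\om'}$ is a composition factor of $\Wh(L(\nu))=T\Wh(L_{x_\nu})$. Then $k_{x_\nu}(V_{\om'})\neq0$ by Lemma~\ref{mult}. Corollary~\ref{key}, applied to a component in $\om'$, gives $n_{x_\mu,x_\nu}\neq0$. So $x_\mu\le x_\nu$, which implies $\mu\le\nu$.

The module $M_P(\la)$ has $L(\la)$ as a quotient, and its other composition factors are $L(\nu)$ with $\nu<\la$. Applying the exact functor $\Wh$ proves (2) and (3).
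\end{proof}

Thus the label $\la$ of an irreducible module $V$ is the least weight for which $V$ is a composition factor of $\Delta(\la,e)$.

\begin{Corollary}
Let $\la$ be standard, and write $[L(\la)]=\sum_\mu c_{\la,\mu}[M_P(\mu)]$. Then
$$
\dim V_{\la,\om}=\frac1{|\pi_0(X_\la)/N|}\sum_\mu c_{\la,\mu}\dim E(\mu).
$$
\end{Corollary}

\begin{proof}
Apply $\Wh$, and note that conjugate modules have the same dimension.
\end{proof}

This sharpens the dimension formula of \cite{L3}. For a general weight, that formula involves a further factor, the dimension of a representation of a subgroup of $\bar A$. We see that the factor is $1$ for standard weights.

\subsection{Finite dimensionality}
Now let $e$ be arbitrary, and place ourselves in case (a). Let $N_0$ be the kernel of Lusztig's quotient for $e\in\g_0$. Apply Theorem~\ref{standard} to $\g_0$, with highest weights normalized as in \S\ref{shw}. The $\Lambda\in\mathcal L$ for which $L(\Lambda,e)$ has integral central character are then labelled by
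$$
\{(\la,\om)\:|\:\la\text{ a standard integral weight of }\g,\ \om\in\pi_0(X_\la)/N_0\}.
$$

\begin{Theorem}\label{criterion}
Let $\Lambda=(\la,\om)$. The module $L(\Lambda,e)$ is finite dimensional if and only if the following conditions hold:
\begin{enumerate}
\item $\O$ is special;
\item $\u_\la\subseteq\Obar$;
\item for one (equivalently, every) $C\in\Cmp$ with $x(C)=x_\la$, we have $\ell(x(gC))\le\ell(x_\la)$ for all $g\in N$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The module $V_\Lambda$ lies over $J_0(\la)$. By Theorem~\ref{hw} and \S\ref{strans}, $L(\Lambda,e)$ is finite dimensional if and only if $x_\la\in\cell$.

Suppose $x_\la\in\cell$. Then (1) holds by Theorem~\ref{known}(2), and (2) holds by \eqref{incl}. Every $C$ with $x(C)=x_\la$ is leading, so it satisfies (3) by Lemma~\ref{lead}(3).

Conversely, suppose that the conditions hold. By (2) and Lemma~\ref{comp}, there are components with $x(C)=x_\la$. Take one satisfying (3). By Lemma~\ref{enough}, some $C'\in NC$ is leading, and then $x_\la\le x(C')$ by Lemma~\ref{lead}(3). Condition (3) forces $x_\la=x(C')\in\cell$.
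\end{proof}

Condition (3) is automatic if $N$ acts trivially on $\Cmp$. This is the case for all special orbits in types A, $\mathrm G_2$ and $\mathrm E_6$.

\subsection{Primitive ideals}
Duflo's map $\la\mapsto J(\la)$ is surjective, and our results provide an explicit section of it. For each special orbit choose $e$ adapted to $\b$ as in \S\ref{snot}. In each $A$-orbit $\Omega\subseteq\Cmp$ choose a component $C$ for which $x(C)$ has maximal length, and put $x_\Omega:=x(C)$.

\begin{Corollary}\label{prim}
The elements $x_\Omega$, for all special orbits and all $\Omega$, are a set of representatives for the left cells of $W$. For antidominant integral $\la^-$, the primitive ideals with the central character of $\la^-$ are the $J(x_\Omega\la^-)$ for which $x_\Omega$ is shortest in its coset modulo the stabilizer of $\la^-$. Each ideal occurs once.
\end{Corollary}

\begin{proof}
The chosen component $C$ is leading, by the argument just given, so $V_C$ lies over $J_{x_\Omega}$. By Theorems~\ref{main} and \ref{known}, the $J_{x_\Omega}$ are the distinct primitive ideals of trivial central character. The fibers of $x\mapsto J_x$ are the left cells \cite[14.15]{Ja}. The rest follows from \S\ref{strans}.
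\end{proof}

\begin{Remark}\label{nonint}
For a non-integral weight $\la$, the primitive ideals with its central character depend only on the integral root system of $\la$ and on the stabilizer of $\la$ \cite{Ja}. Their associated varieties are given by truncated induction of Springer representations \cite{BV,Jo}. So Corollary~\ref{prim}, applied to the integral root system, lists the $A$-orbits of finite dimensional irreducible $\W$-modules for every central character. Our argument does not label the modules inside such an orbit. For their Grothendieck group see \cite{BL}.
\end{Remark}

\section{Special cases}

We finish by making the results explicit in two situations.

\subsection{Type A}
Let $\g=\mathfrak{gl}_n$. Then $\u_\la$ is spanned by the matrix units $e_{i,j}$ with $i<j$ and $\la_i\le\la_j$. In case (a), the blocks of $\g_0$ are the rows of a diagram, and $\la$ is standard when its rows are weakly increasing. A general element of $\u_\la$ has Jordan type equal to the Robinson--Schensted shape of $\la$ \cite{St}. So Theorem~\ref{criterion} recovers the criterion in \cite[\S5.2]{BGK}, for any ordering of the rows.

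Now take case (b), with $e$ of rectangular Jordan type. The blocks of $\h$ are the columns of the rectangle. The open orbit in $\g(2)$ consists of the tuples of invertible maps between adjacent columns. Strict dominance for $\h$ says that the columns of $\la$ are strictly decreasing. The space $\u_\la\cap\g(2)$ meets the open orbit exactly when, in addition, the rows are weakly increasing. So the standard weights are the semistandard tableaux of \cite{BK}.

\subsection{A distinguished orbit}
Let $\g$ be of type $\mathrm G_2$, with short simple root $\al$ and long simple root $\beta$. Let $e$ be subregular. It is distinguished, $\bar A=A=S_3$, and $\h\cong\mathfrak{gl}_2$ has roots $\pm\al$. The space $\g(2)$ is the space of binary cubics, and $e$ is a cubic with distinct roots.

There are two standard elements of $W^P$. For $x=s_\al$, the space $\u_x$ contains all of $\g(2)$, and $X_x=\mathbb P^1$. For $x=s_\al s_\beta$, the space $\u_x\cap\g(2)$ consists of the cubics with a given root, and $X_x$ is the set of the three roots of $e$. For longer $x$, all cubics in $\u_x$ have a double root.

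Let $\la^-$ be regular, with $\langle\la^-,\al^\vee\rangle=-a$ and $\langle\la^-,\beta^\vee\rangle=-b$ for positive integers $a,b$. By Theorem~\ref{standard}, there are four finite dimensional irreducible modules with this central character. One is $\Delta(s_\al\la^-,e)$, of dimension $a$. The module $\Delta(s_\al s_\beta\la^-,e)$ has dimension $a+3b$, and contains the first module once. The quotient is the direct sum of the other three. Each has dimension $b$, and they are labelled by the roots of the cubic $e$.

\end{document}
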